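\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sC}{\mathsf C}
\newcommand{\fr}{^{(1)}}
\newcommand{\h}{\hbar}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cEnd}{\mathcal End}
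\newcommand{\cHom}{\mathcal Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Symplectic resolutions in every odd characteristic]{Tilting bundles and derived equivalences for symplectic resolutions in every odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety with an exact symplectic form over an algebraically closed field of characteristic $p>2$, and let $\pi:X\to Y$ be a projective morphism with $\pi_*\cO_X=\cO_Y$. We prove that $X$ has a tilting bundle \'etale locally on $Y$ if and only if $R^i\pi_*\cO_X=0$ for all $i>0$. If this holds and $\pi$ is birational, then every projective crepant resolution of $Y$ is derived equivalent to $X$, globally on $Y$. Kaledin proved the local forms of these statements in characteristic $0$, by reduction modulo a sufficiently large prime. Here $p$ is any odd prime and no lift to characteristic $0$ is used. The method is to iterate Frobenius-constant quantization. As an application, the Brauer classes $[\cD_{X,\alpha}]$ studied by Kubrak and Travkin descend to $Y\fr$ for all such $X$.
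\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\subsection{Motivation}
Let $\pi:X\to Y$ be a projective symplectic resolution in characteristic $0$. Kaledin \cite[Theorems 1.4 and 1.6]{Kal} proved that, \'etale locally on $Y$, the variety $X$ carries a tilting bundle and is derived equivalent to every other projective crepant resolution of $Y$. The second statement is a local case of the conjecture of Bondal--Orlov \cite{BO} and Kawamata \cite{Kaw} that $K$-equivalence implies derived equivalence.

The proof follows earlier work on the Springer resolution \cite{BMR} and on quotient singularities \cite{BK2}. One reduces $X$ modulo $p$ and takes a Frobenius-constant quantization \cite{BK1}. This is an Azumaya algebra on the Frobenius twist $X\fr$, and the tilting bundle is a splitting bundle for it. To make the equivalences global, Kubrak and Travkin \cite{KT} asked whether the Brauer classes that arise descend to $Y\fr$. They proved that they do for general reductions of resolutions with conical slices.

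Although these arguments take place in characteristic $p$, they do not produce a tilting bundle for a \emph{given} $p$. There are two reasons.

First, the quantization depends on a parameter in $\Pic(X)/p$. The splitting bundle generates the derived category only if this parameter avoids a bad set. For small $p$ every parameter can be bad: for $T^*(G/B)$ there are no regular weights when $p$ is less than the Coxeter number.

Second, the bad set is controlled by the twistor deformation of $X$ along an ample line bundle. In characteristic $0$ its generic fiber is affine, because the degree of a curve is nonzero in the ground field. In characteristic $p$ this fails. For example, the twistor deformation of the Hilbert scheme of $p$ points in the plane contains the projective spaces of cyclic vectors in the $p$-dimensional modules over the Weyl algebra.

There are other constructions of tilting bundles in special situations, such as fibers of dimension one \cite{VdB} and Coulomb branches \cite{We}; see also \cite{Lo2} for $p\gg0$. We know of no earlier general result at a fixed prime.

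This paper removes both obstacles for all odd $p$. Quantizing a bundle without higher self-extensions and applying the splitting gives another such bundle on $X\fr$. As an abstract scheme, $X\fr$ is isomorphic to $X$. We therefore obtain an operation $\Phi$ on bundles on $X$, and we can \emph{iterate} it. After $r$ steps the parameter lies in $\ZZ/p^r$, while the total length of the unwanted $\Ext$ groups, summed over all parameters, does not grow. So some parameter is good once $r$ is large. In place of generic affineness we use an integer invariant which strictly drops on the generic twistor fiber, and we argue by induction.

\subsection{Plan of the paper}\label{plan}
Fix an algebraically closed field $k$ of characteristic $p>2$. A vector bundle $T$ on a scheme $X$ is \emph{pretilting} if $\Ext^i(T,T)=0$ for $i>0$. It is \emph{tilting} if, in addition, it generates $\Perf(X)$ as a thick subcategory. If $X$ is regular and projective over an affine scheme, a tilting bundle gives an equivalence $D^b(\Coh X)\simeq D^b(\End(T)\text{-mod})$, and $\End(T)$ has finite global dimension \cite[Theorem 7.6]{HV}.

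Our main theorem is the following.

\begin{thm}\label{A}
Let $\pi:X\to Y$ be a projective morphism of varieties over $k$ with $\pi_*\cO_X=\cO_Y$. Assume that $X$ is smooth and has a $1$-form $\eta$ such that $d\eta$ is nondegenerate. Then the following are equivalent:
\begin{enumerate}
\item $R^i\pi_*\cO_X=0$ for all $i>0$;
\item every point of $Y$ has an affine \'etale neighbourhood $V$ such that $X\times_YV$ has a tilting bundle.
\end{enumerate}
If they hold and $\pi$ is conical, then $X$ itself has a tilting bundle.
\end{thm}

Here \emph{conical} means that $Y=\Spec\bigoplus_{i\ge0}A_i$ with $A_0=k$, and that the resulting $\Gm$-action lifts to $X$. A symplectic form which is homogeneous of weight prime to $p$ is automatically exact.

Derived equivalences exist globally even without a $\Gm$-action.

\begin{thm}\label{B}
Assume that $\pi$ is birational and satisfies the equivalent conditions of Theorem~\ref{A}. Let $\pi^+:X^+\to Y$ be a projective birational morphism from a smooth variety with trivial canonical bundle. Then there is a $Y$-linear equivalence $D^b(\Coh X)\simeq D^b(\Coh X^+)$.
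\end{thm}

For a $1$-form $\alpha$ on $X\fr$, let $\cD_{X,\alpha}$ be the restriction of the Azumaya algebra of crystalline differential operators to the graph of $\alpha$. In the exact symplectic case we obtain the descent theorem of \cite{KT} at every odd prime, without conical slices.

\begin{cor}\label{C}
Under the equivalent conditions of Theorem~\ref{A}, every class $[\cD_{X,\alpha}]$ is the pull-back of a $p$-torsion class in $H^2_{\text{\rm\'et}}(Y\fr,\Gm)$.
\end{cor}

In Sect.~\ref{s:quant} we construct the quantizations. For smooth varieties their existence is due to Bezrukavnikov and Kaledin \cite{BK1}. We need a torus-equivariant version with an anti-involution, on schemes which are not of finite type, so we give a direct proof. In characteristic $0$, quantizations with such an anti-involution appear in \cite{Lo1}.

In Sect.~\ref{s:split} we use the anti-involution to split the quantization \'etale locally on the base, and we define $\Phi$.

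In Sect.~\ref{s:twistor} we construct twistor deformations in characteristic $p$ and the invariant used in the induction. An essential input is the observation of \cite{KT} that $1-\sC$ is surjective on $1$-forms locally on $Y$, where $\sC$ is the Cartier operator. Twistor deformations, and their quantization over an Artin--Schreier cover, are ideas of Kaledin \cite{Kal}.

Sect.~\ref{s:vanish} contains the length inequality (Proposition~\ref{length}) and the vanishing theorem it implies (Theorem~\ref{vanishing}). This is the core of the paper. We deduce Theorem~\ref{A} in Sect.~\ref{s:tilt} and Theorem~\ref{B} in Sect.~\ref{s:global}. Sect.~\ref{s:appl} contains Corollary~\ref{C} and examples.

\subsection{Remaining questions}
Our method leaves three points open.

\medskip\noindent\textbf{Question 1.} Do the theorems hold for $p=2$? We divide by $2$ both to construct the quantization and to split it.

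\medskip\noindent\textbf{Question 2.} Can exactness of the symplectic form be dropped? Our construction needs a primitive from the first step on.

\medskip\noindent\textbf{Question 3.} If $\pi$ is birational, is condition (1) of Theorem~\ref{A} automatic? In characteristic $0$ this is the Grauert--Riemenschneider theorem.

\section{Frobenius twist and quantizations}\label{s:quant}

\subsection{Conventions}
Base rings are Noetherian $F$-finite $\Fp$-algebras. They are excellent \cite{Ku}. We write $\Ext^{>0}=\bigoplus_{i>0}\Ext^i$. We often use Nakayama's lemma in the following form. Let $K$ be a bounded above complex with finitely generated cohomology over a local ring. Then $K$ has no cohomology in positive degrees if and only if the same holds for its derived base change along a given local homomorphism.

Let $X$ be regular and $F$-finite. Then $\Omega^1=\Omega^1_{X/\Fp}$ is locally free of finite rank, and functions whose differentials form a basis of it form a $p$-basis \cite{Ty}. In particular affine open subsets of $X$ are formally smooth over $\Fp$. Let $B^1\cong\cO/\cO^p$ and $Z^1$ be the sheaves of exact and closed $1$-forms. There are exact sequences of \'etale sheaves
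\begin{gather}
0\to B^1\to Z^1\xrightarrow{\ \sC\ }\Omega^1\to0,\label{cartier}\\
0\to\cO^\times/\cO^{\times p}\xrightarrow{d\log}Z^1\xrightarrow{1-\sC}\Omega^1\to0,\label{milne}
\end{gather}
where $\sC(f^p\alpha)=f\sC(\alpha)$. For smooth varieties see \cite[III.4.14]{Mi}. The general case follows by passing to the limit, using Popescu's theorem \cite{Po} that a regular homomorphism of Noetherian rings is a filtered colimit of smooth ones. If $H^{>0}(X,\cO)=0$, then $H^{>0}(X,B^1)=0$.

The Frobenius twist is $X\fr=(X,\cO_X^p)$. The map $f\mapsto f^p$ identifies it with $X$, and we write $E\fr$ for the bundle corresponding to $E$. For a line bundle $L$ we have $L\fr\otimes_{\cO^p}\cO=L^p$.

\subsection{Hamiltonian schemes}
We need a class of objects which is closed under localization on the base and under twistor deformation.

\begin{defn}
A \emph{Hamiltonian scheme} over $R$ consists of:
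\begin{itemize}
\item a connected regular scheme $X$, projective over $R$, with $R\Gamma(X,\cO_X)=R$;
\item line bundles $L_1,\dots,L_m$ on $X$, where $m\ge0$;
\item a $1$-form $\eta$ of weight $0$ on the $\Gm^m$-torsor $Z=\Spec_X\bigoplus_{\chi\in\ZZ^m}L_\chi$, such that $d\eta$ is nondegenerate. Here $L_\chi=\bigotimes_jL_j^{\chi_j}$.
\end{itemize}
It is \emph{local} if $R$ is a strictly henselian local ring. We then write $\fm$ for the maximal ideal and $\kappa$ for the residue field.
\end{defn}

For a point $y\in\Spec R$, not necessarily closed, let $X_y$ be the base change of $X$ to a strict henselization at $y$. It is a local Hamiltonian scheme. Under condition (1) of Theorem~\ref{A}, every point $y\in Y$ gives in the same way a local Hamiltonian scheme $X_y$ with $m=0$.

Let $\xi_1,\dots,\xi_m$ be the vector fields generating the torus action on $Z$. The functions $t_j=\eta(\xi_j)\in R$ are the \emph{moments}. If $z_j$ are local generators of the $L_j$, then $\eta-\sum t_j\,d\log z_j$ is a form on $X$. Comparing these forms on overlaps gives
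\begin{equation}\label{period}
\sum_jt_j\,c_1(L_j)=0\quad\text{in }H^1(X,\Omega^1).
\end{equation}

\begin{lem}\label{darboux}
\'Etale locally on $X$ there are functions $x_1,y_1,\dots,x_n,y_n,f$ and generators $z_j$ of $L_j$ such that the $x_i,y_i,t_j$ form a $p$-basis and
\begin{equation}\label{chart}
\eta=\sum_iy_i\,dx_i+\sum_jt_j\,d\log z_j+df .
\end{equation}
\end{lem}

\begin{proof}
Work on an affine open subset with a $p$-basis and generators $z_j$. Then $d\eta=\omega+\sum dt_j\wedge d\log z_j$ for a $2$-form $\omega$ on $X$. Nondegeneracy means that the $dt_j$ are independent and $\omega$ is nondegenerate modulo them. So $\Omega^1$ has rank $2n+m$ for some $n$. For any solution of \eqref{chart} with this $n$, the forms $dx_i,dy_i,dt_j$ are a basis.

We solve \eqref{chart} for $x_i,y_i,f$ and for units $g_j$ which replace $z_j$ by $g_jz_j$. The module $\cO$ is finite free over $\cO^p$, and $d$ is $\cO^p$-linear. Hence the solutions with values in $\cO\otimes_{\cO^p}C$, for a variable $\cO^p$-algebra $C$, form a scheme of finite type over $\cO^p$. It suffices to show that this scheme is smooth and surjective. The linearization of the right hand side of \eqref{chart} is
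\begin{equation}\label{linear}
\sum(\delta y_i\,dx_i-\delta x_i\,dy_i)-\sum\frac{\delta g_j}{g_j}\,dt_j+d\Big(\delta f+\sum y_i\,\delta x_i+\sum t_j\frac{\delta g_j}{g_j}\Big).
\end{equation}
At a solution it is surjective onto $\Omega^1\otimes_{\cO^p}C$. This proves smoothness.

Now let $C$ be an algebraically closed field. Then $\cO\otimes_{\cO^p}C$ is a truncated polynomial ring, with maximal ideal $\fn$. By linear algebra, choose $x_i,y_i,g_j$ so that the differentials of the two sides of \eqref{chart} agree modulo $\fn$. A closed form with coefficients of degree at most $1$ is exact, since $p>2$. So we can choose $f$ such that \eqref{chart} holds modulo $\fn^2\Omega^1$. An error in $\fn^s\Omega^1$ with $s\ge2$ is cancelled in \eqref{linear} by variations in $\fn^s$, and the new error lies in $\fn^{2s-1}\Omega^1$. Since $\fn$ is nilpotent, we reach a solution.
\end{proof}

We call such data on an affine \'etale $U\to X$ a \emph{chart}.

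\subsection{Weyl algebras}
Regard $\cO_Z$ as a $\ZZ^m$-graded sheaf of algebras on $X$. In a chart put $x_{n+j}=z_j$ and $y_{n+j}=t_j/z_j$. Then $\eta=\sum_{i\le n+m}y_i\,dx_i+df$, and the $x_i,y_i$ form a homogeneous $p$-basis of $\cO_Z$. Normalize the Poisson bracket of $d\eta$ by $\{y_i,x_i\}=1$.

The \emph{Weyl algebra} $\cW$ of the chart is the graded algebra over $\cO_Z^p(U)[[\h]]$ with generators $X_i,Y_i$ and relations
\[
[Y_i,X_j]=\delta_{ij}\h,\qquad[X_i,X_j]=[Y_i,Y_j]=0,\qquad X_i^p=x_i^p,\qquad Y_i^p=y_i^p .
\]
Completions are taken in each weight separately. The algebra $\cW$ is free on the ordered monomials with exponents less than $p$, and $\cW/\h=\cO_Z(U)$. It has an anti-involution $\tau$ which fixes $\cO_Z^p$ and the generators, and sends $\h$ to $-\h$.

All isomorphisms between such algebras are required to be graded and $\cO_Z^p[[\h]]$-linear, to commute with $\tau$, and to be the identity modulo $\h$.

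\begin{lem}\label{twocharts}
Any two charts on $U$ have isomorphic Weyl algebras.
\end{lem}

\begin{proof}
Let $\cW$ belong to the first chart. Write $u_a$ for the coordinates $x_i',y_i'$ of the second, and $u_{a^*}$ for the coordinate conjugate to $u_a$. The brackets $c_{ab}=\{u_a,u_b\}$ are constants, and $H_a=\{u_a,-\}$ equals $\pm\partial/\partial u_{a^*}$. By the Cartier isomorphism:
\begin{itemize}
\item a closed $1$-form $\gamma$ is exact if and only if $H_a^{p-1}\gamma(H_a)=0$ for all $a$;
\item a closed $2$-form $\beta$ is exact if and only if $H_a^{p-1}H_b^{p-1}\beta(H_a,H_b)=0$ for all $a,b$.
\end{itemize}
Choose homogeneous $\tau$-fixed lifts $U_a\in\cW$ of the $u_a$. We will correct them so that they satisfy the defining relations. A function killed by all $H_a$ lies in $\cO_Z^p$. By induction on $e$ this gives
\begin{equation}\label{center}
[v,U_b]\in\h^{e+1}\cW\text{ for all }b\quad\Longrightarrow\quad v\in\cO_Z^p[[\h]]+\h^e\cW .
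\end{equation}

\emph{Commutators.} Suppose that $[U_a,U_b]\equiv\h c_{ab}+\h^{s+1}\beta_{ab}$ modulo $\h^{s+2}$, with $s\ge1$. Applying $\tau$ shows that $\beta_{ab}=0$ if $s$ is odd, so let $s$ be even. By the Jacobi identity, $\beta_{ab}=\beta(H_a,H_b)$ for a closed $2$-form $\beta$ of weight $0$. We have
\[
[U_a^p,U_b^p]=(\ad U_a)^{p-1}(\ad U_b)^{p-1}[U_a,U_b]\equiv\h^{2p+s-1}H_a^{p-1}H_b^{p-1}\beta_{ab}\pmod{\h^{2p+s}}.
\]
On the other hand $[U_a^p,U_b]=(\ad U_a)^{p-1}[U_a,U_b]$ is divisible by $\h^{p+s}$. By \eqref{center}, $U_a^p\in\cO_Z^p[[\h]]+\h^{p+s-1}\cW$. Hence $[U_a^p,U_b^p]$ is divisible by $\h^{2p+2s-1}$. Comparing the two estimates, we see that $\beta$ is exact: $\beta_{ab}=H_a\gamma_b-H_b\gamma_a$ with $\gamma_a$ of the same weight as $u_a$. Replace $U_a$ by $U_a-\h^s\wt\gamma_a$, where $\wt\gamma_a$ is a $\tau$-fixed lift of $\gamma_a$. This removes $\beta$. In the limit, $[U_a,U_b]=\h c_{ab}$.

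\emph{Powers.} Now $U_a^p$ is central and $\tau$-fixed. So $U_a^p=u_a^p+\sum_{e}\h^ec_e$, where $c_e\in\cO_Z^p$ and $e\ge2$ is even. Let $D$ be the continuous $\cO_Z^p$-linear derivation of $\cW$ with $D\h=\h$, $DX_i=0$, $DY_i=Y_i$. Modulo $\h$ it sends $g$ to $(\sum y_i\,dx_i)(\{g,-\})$. Since $\sum y_i\,dx_i=\sum y_i'\,dx_i'+df'$ for some $f'$, the reduction of $DU_a$ is either $H_af'$ or $u_a+H_af'$. Both are killed by $H_a^{p-1}$. Therefore
\[
\sum_ee\,\h^ec_e=D(U_a^p)=(\ad U_a)^{p-1}(DU_a)\equiv0\pmod{\h^p},
\]
and $c_e=0$ for $e\le p$.

So the first error term has the form $\h^{p-1+s}c$, with $s\ge2$ even. Replace $U_a$ by $U_a+\h^scU_{a^*}^{p-1}$. This preserves the commutators, the weight and $\tau$-invariance. By Jacobson's formula it changes $U_a^p$ by $-\h^{p-1+s}c$ plus a multiple of $\h^{ps}$. As $ps>p-1+s$, the error term disappears. In the limit, $U_a^p=u_a^p$.
\end{proof}

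\begin{lem}\label{aut}
Let $\varphi$ be an automorphism of $\cW$ with $\varphi\equiv1$ modulo $\h^s$.
\begin{enumerate}
\item If $s$ is odd, then $\varphi\equiv1$ modulo $\h^{s+1}$.
\item If $s\ge2$ is even, then $\varphi\equiv1+\h^s\{g,-\}$ modulo $\h^{s+1}$, for some $g\in\cO_X(U)$.
\item In (2), every $g$ occurs for an automorphism given by conjugation by an element congruent to $1+\h^{s-1}g$ modulo $\h^s$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U_a$ be the generators of $\cW$, and write $\varphi(U_a)\equiv U_a+\h^s\gamma_a$. Since $\varphi$ commutes with $\tau$, we get (1). For even $s$, the commutation relations give $H_a\gamma_b=H_b\gamma_a$. Jacobson's formula and $\varphi(U_a)^p=U_a^p$ give $H_a^{p-1}\gamma_a=0$. So the $\gamma_a$ are the components of an exact form of weight $0$, which proves (2).

For (3), take a $\tau$-fixed lift $\wt g$ of weight $0$ and put $v=(1+\h^{s-1}\wt g/2)(1-\h^{s-1}\wt g/2)^{-1}$. Then $\tau(v)=v^{-1}$, so conjugation by $v$ commutes with $\tau$.
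\end{proof}

\subsection{Quantizations}
A \emph{quantization} of a Hamiltonian scheme is a graded sheaf $\cA=\bigoplus_\chi\cA_\chi$ of $\cO_Z^p[[\h]]$-algebras on $X_{\text{\'et}}$, with an anti-involution $\tau$ and an identification $\cA/\h=\cO_Z$, which is locally isomorphic to the Weyl algebra of a chart.

\begin{prop}\label{quantization}
A quantization exists and is unique up to isomorphism.
\end{prop}

\begin{proof}
Take a finite covering by charts, and choose isomorphisms on the overlaps by Lemma~\ref{twocharts}. Suppose that the cocycle condition holds modulo $\h^s$. By Lemma~\ref{aut}, its failure modulo $\h^{s+1}$ is zero for odd $s$, and is a \v Cech $2$-cocycle with values in $B^1$ for even $s$. Since $H^2(X,B^1)=0$, Lemma~\ref{aut}(3) lets us remove it without changing the isomorphisms modulo $\h^s$. In the limit we obtain a descent datum. Uniqueness follows in the same way from $H^1(X,B^1)=0$.
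\end{proof}

In a chart, put $\mu_j=X_{n+j}Y_{n+j}+\h/2$. This is a $\tau$-fixed lift of $t_j$, and
\begin{equation}\label{moment}
[\mu_j,a]=\h\chi_ja\quad(a\in\cA_\chi),\qquad\mu_j^p-\h^{p-1}\mu_j=t_j^p .
\end{equation}
Two elements of $\cA_0$ satisfying \eqref{moment} differ by a central $c$ with $c^p=\h^{p-1}c$. Locally such a $c$ lies in $\Fp\h$, so it is zero if it is $\tau$-fixed. Hence the $\mu_j$ glue to global sections. Put
\[
B=R^p[[\h]][\mu_1,\dots,\mu_m]/(\mu_j^p-\h^{p-1}\mu_j-t_j^p).
\]
The group $(\ZZ/p)^m$ acts on $B$ by $\theta_\chi(\mu_j)=\mu_j+\h\chi_j$. This makes $B[\h^{-1}]$ an \'etale torsor over $R^p((\h))$.

For an $R^p$-algebra $S$, write $X_S=X\fr\otimes_{R^p}S$. For a bundle $E$ on $X$, write $E_S$ for the pull-back of $E\fr$ to $X_S$. By Grothendieck's existence theorem, the $\cA_\chi$ are coherent sheaves on $X_{R^p[[\h]]}$. The following facts are visible in the charts, whose completions form a flat covering of this scheme:
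\begin{itemize}
\item $\cA_0[\h^{-1}]$ is an Azumaya algebra of rank $p^{2n}$ on $X_{B[\h^{-1}]}$;
\item $\cA_\chi$ is an invertible $\cA_0$-bimodule, and its two $B$-actions differ by $\theta_\chi$;
\item $\cA_\chi\otimes_{\cA_0}\cA_{\chi'}=\cA_{\chi+\chi'}$ and $\cA_{p\chi}=\cA_0\otimes_{\cO^p}L_\chi\fr$.
\end{itemize}

\section{Splitting \'etale locally}\label{s:split}

\subsection{Setup}
In this section $X$ is a local Hamiltonian scheme over $R$. We use the same letter for a prime of $R$ and the corresponding prime of $R^p$. Choose a prime $\fp$ of $B[\h^{-1}]$ over the maximal ideal $\fm R^p((\h))$, and let $S$ be the strict henselization of $B[\h^{-1}]$ at $\fp$. Since $R$ is excellent, $R^p\to S$ is a regular local homomorphism. The next lemma lets us eliminate $\h$.

\begin{lem}\label{rigid}\leavevmode
\begin{enumerate}
\item Any finite diagram of bundles on $X_S$ can be specialized to $X\fr$. The specialization preserves the terms pulled back from $X\fr$, isomorphisms, short exact sequences, and the vanishing of $\Ext^{>0}$ between terms. Apart from the last point, the same holds over an open subset of $X$.
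\item Every pretilting bundle on $X_S$ is isomorphic to $E_S$ for a pretilting bundle $E$ on $X$, unique up to isomorphism. In particular $\Pic X_S=\Pic X$.
\item The Brauer class of any Azumaya algebra on $X_S$ is pulled back from $X\fr$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Popescu's theorem the diagram is pulled back along a map $s:\Spec S\to V$, where $V$ is a smooth affine $R^p$-scheme. Since $V$ and $S$ are flat over $R^p$, the cohomology of a bundle on $X_V$ commutes with derived base change along $s$, and also along sections of $V$. By Nakayama's lemma, the required vanishing holds on $X_V$ after we shrink $V$ around the image of the closed point. Now restrict to a section of $V$. Sections exist, and their closed points are dense in the closed fiber, because $R^p$ is strictly henselian.

(2) Uniqueness follows from (1). For existence, spread the bundle to a pretilting bundle $\cE$ on $X_V$. Let $\cE_1,\cE_2$ be its two pull-backs to $X_{V\times V}$, the product being taken over $R^p$. The conormal sheaf of the diagonal is locally free and $\Ext^1(\cE,\cE)=0$. So the identity of $\cE$ extends to all infinitesimal neighbourhoods of the diagonal. By the theorem on formal functions, it is the restriction of a homomorphism $\cE_1\to\cE_2$. By properness this is an isomorphism over an open set $V'\subset V\times V$ containing the diagonal. Density of rational points survives extension of the residue field. Hence there is a section $v$ of $V$ such that $(s,v)$ maps $\Spec S$ into $V'$. Then $s^*\cE$ is the pull-back of $v^*\cE$.

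(3) Spread the algebra to $X_V$, and let $\mathcal B_1,\mathcal B_2$ be its pull-backs to $X_{V\times V}$. Then $\mathcal B_1\otimes\mathcal B_2^{\rm op}$ is split over the diagonal. As $H^2(X_V,\cO)=0$, the splitting extends to all infinitesimal neighbourhoods. By Grothendieck's existence theorem it extends to the completion of $\cO(V\times V)$ along the diagonal. This completion is a regular $\cO(V\times V)$-algebra. By Popescu's theorem there is a splitting over a smooth $(V\times V)$-scheme whose image $V'$ contains the diagonal. Choose $v$ as in (2). The point $(s,v)$ lifts to this smooth scheme, since $S$ is strictly henselian. This proves (3).
\end{proof}

\begin{prop}\label{split}
The pull-back $\cA_S$ of $\cA_0$ to $X_S$ is a split Azumaya algebra.
\end{prop}

\begin{proof}
The primes of $B[\h^{-1}]$ over $\fm R^p((\h))$ form one orbit of $(\ZZ/p)^m$. The bimodules $\cA_\chi$ show that the statement does not depend on the choice of $\fp$ in this orbit.

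Let $\sigma$ be the involution of $B$ which fixes $R^p$ and the $\mu_j$ and sends $\h$ to $-\h$. The orbit has odd cardinality, so we may assume that $\sigma$ fixes $\fp$. Extend $\sigma$ to an automorphism of $S$. The anti-involution $\tau$ gives $\sigma^*[\cA_S]=-[\cA_S]$. Lemma~\ref{rigid}(3) gives $\sigma^*[\cA_S]=[\cA_S]$. So $[\cA_S]$ is killed by $2$. It is also killed by $p^n$, hence it is zero.
\end{proof}

\subsection{Frobenius operators}
Fix a splitting $\cA_S\cong\cEnd(Q)$. Let $E$ be a pretilting bundle on $X$. Since $\Ext^2(E,E)=0$, it deforms to a locally free right $\cA_0$-module $E_\h$. Since $\Ext^1(E,E)=0$, the deformation is unique up to isomorphism, and every endomorphism of $E$ lifts to it.

For two pretilting bundles $E,F$ put
\[
M(E,F)=\bigoplus_{i>0}H^i\big(\cHom_{\cA_0}(E_\h,F_\h)\big).
\]
This is a finitely generated $B$-module. The long exact sequence for multiplication by $\h$ gives an injection
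\begin{equation}\label{reduce}
M(E,F)/\h M(E,F)\hookrightarrow\Ext^{>0}(E,F).
\end{equation}
Write $E_\h\otimes Q$ for the vector bundle $(E_\h\otimes_BS)\otimes_{\cA_S}Q$ on $X_S$. By flat base change and Morita equivalence,
\begin{equation}\label{generic}
M(E,F)\otimes_BS=\Ext^{>0}(E_\h\otimes Q,F_\h\otimes Q).
\end{equation}
Taking $F=E$, we see that $E_\h\otimes Q$ is pretilting. So Lemma~\ref{rigid}(2) applies to it.

\begin{defn}
The \emph{Frobenius operator} attached to $(\fp,Q)$ sends a pretilting bundle $E$ on $X$ to the pretilting bundle $\Phi E$ on $X$ determined by
\[
(\Phi E)_S\cong E_\h\otimes Q .
\]
\end{defn}

It is defined on isomorphism classes and multiplies ranks by $p^n$.

\begin{lem}\label{phi}
Let $\Phi$ be a Frobenius operator, and let $E,F$ be pretilting.
\begin{enumerate}
\item $\Phi(E\otimes L^p)\cong\Phi(E)\otimes L$ for every line bundle $L$.
\item For each $y\in\Spec R$ there is a Frobenius operator $\Phi_y$ on $X_y$ such that $(\Phi E)_y\cong\Phi_y(E_y)$ for all $E$.
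\item The support of $\Ext^{>0}(\Phi E,\Phi F)$ in $\Spec R$ is contained in that of $\Ext^{>0}(E,F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $(E\otimes L^p)_\h=E_\h\otimes_{\cO^p}L\fr$.

(2) Let $R_1$ be the strict henselization at $y$. The quantization and $E_\h$ pull back to $X_y$, and the corresponding ring is $B_1=B\otimes_{R^p[[\h]]}R_1^p[[\h]]$. By going down, $\fp$ contains a prime over $yR^p((\h))$. Choose a prime $\fp_1$ of $B_1[\h^{-1}]$ over it and over $\fm_1R_1^p((\h))$. Let $S_1$ be the strict henselization at $\fp_1$. As $S$ is ind-\'etale over $B[\h^{-1}]$, the map $B\to S_1$ extends to $S\to S_1$. Define $\Phi_y$ by $\fp_1$ and the pull-back of $Q$. The two bundles in question become isomorphic over $S_1$, so they are isomorphic by Lemma~\ref{rigid}(2).

(3) By (2) it suffices to treat the closed point. There the claim follows from \eqref{reduce}, Nakayama's lemma and \eqref{generic}.
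\end{proof}

\section{Twistor deformations}\label{s:twistor}

\subsection{The Picard group modulo $p$}
Let $X$ be a local Hamiltonian scheme over $R$. The next lemma is a form of the local splitting theorem of Kubrak and Travkin \cite[Sect.~2]{KT}, and the proof is adapted from theirs.

\begin{lem}\label{AS}
The map $1-\sC:H^0(X,Z^1)\to H^0(X,\Omega^1)$ is surjective.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_N$ generate the $R$-module $H^0(X,\Omega^1)$. By \eqref{cartier} there are closed forms $f_j$ with $\sC f_j=e_j$. Write $f_j=\sum_ia_{ij}e_i$. Then
\[
(\sC-1)\sum_jr_j^pf_j=\sum_i\Big(r_i-\sum_ja_{ij}r_j^p\Big)e_i .
\]
The map $(r_i)\mapsto(r_i-\sum_ja_{ij}r_j^p)$ is an \'etale endomorphism of the group scheme $\mathbb G_{a,R}^N$. On each geometric fiber its image is an open subgroup, so it is surjective. Since $R$ is strictly henselian, it is surjective on $R$-points.
\end{proof}

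Represent $R\Gamma(X,\Omega^1)$ by a minimal bounded above complex $P^\bullet$ of finite free $R$-modules. Put $C=\coker(P^0\to P^1)$, so that $H^1(X,\Omega^1)\subset C$. Our induction will use the integer
\[
\eps(X)=\dim_\kappa H^1\big(R\Gamma(X,\Omega^1)\otimes^L_R\kappa\big)=\dim_\kappa C/\fm C .
\]
For every $y\in\Spec R$ we have
\begin{equation}\label{semicont}
\eps(X_y)\le\dim_{\kappa(y)}C\otimes_R\kappa(y)\le\eps(X).
\end{equation}

\begin{lem}\label{pic}
The map $c_1:(\Pic X/p)\otimes_{\Fp}\kappa\to C/\fm C$ is injective. In particular $\Pic X/p$ is finite.
\end{lem}

\begin{proof}
The inverse Cartier operator $\Omega^1\to\Omega^1/B^1$ is Frobenius-linear. The projection $\Omega^1\to\Omega^1/B^1$ is an isomorphism on cohomology in positive degrees. Together they give a Frobenius-linear morphism from $P^\bullet$ to its truncation $[C\to P^2\to\cdots]$ in the derived category. Represent it by a map of complexes. In degree $1$ this map induces a Frobenius-linear endomorphism $\phi$ of $C$. It fixes every class $c_1(L)$, because $\sC$ fixes logarithmic forms.

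Suppose that $c_1(L)\in\fm C$. Applying $\phi$ repeatedly gives $c_1(L)\in\bigcap_e\fm^{p^e}C=0$. The map $\sC:H^1(X,Z^1)\to H^1(X,\Omega^1)$ is injective by \eqref{cartier}, so the class of $L$ in $H^1(X,Z^1)$ is zero. By \eqref{milne} and Lemma~\ref{AS}, its class in $H^1(X,\cO^\times/\cO^{\times p})$ is zero. Thus $L$ is a $p$-th power.

So $\Pic X/p$ embeds into the $\phi$-fixed vectors of $C/\fm C$. Fixed vectors which are independent over $\Fp$ are independent over $\kappa$. Indeed, take a shortest relation among them, with one coefficient equal to $1$, and subtract from it its image under $\phi$.
\end{proof}

\subsection{Construction of the deformation}

\begin{prop}\label{twistor}
Let $X$ be a local Hamiltonian scheme over $R$, and let $L_{m+1}$ be a line bundle on $X$. There is a local Hamiltonian scheme $(\wt X,\wt L_1,\dots,\wt L_{m+1},\wt\eta)$ over a ring $\wt R$, with last moment $t$, such that:
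\begin{enumerate}
\item $t$ is a nonzerodivisor, $\wt R$ is $t$-adically complete, and $\wt R/t=R$. Setting $t=0$ gives $X$, the bundles $L_j$ and the pull-back of $\eta$.
\item Every pretilting bundle $E$ on $X$ extends uniquely to a pretilting bundle $\wt E$ on $\wt X$. In particular $\Pic\wt X=\Pic X$.
\item $\eps(\wt X)=\eps(X)$.
\item For each Frobenius operator $\Phi$ on $X$ there is one, $\wt\Phi$, on $\wt X$ with $(\wt\Phi\wt E)|_X\cong\Phi E$ for all $E$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We construct by induction flat deformations $X_e$ of $X$ over $\Fp[t]/t^{e+1}$, together with deformations of the $m+1$ line bundles. On the associated torsor we construct a relative $1$-form $\eta_e$ of weight $0$ with $\eta_e(\xi_{m+1})=t$. We start with the pull-back $\eta_0$ of $\eta$.

Let $\mathcal T$ be the sheaf on $X$ of vector fields of weight $0$ on the $\Gm^{m+1}$-torsor over $X$. Let $\mathcal F$ be the sheaf of $1$-forms of weight $0$ which kill $\xi_{m+1}$. Consider the Lie derivative
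\[
\lambda:\mathcal T\to\mathcal F,\qquad v\mapsto\iota_vd\eta_0+d(\eta_0(v)).
\]
The first summand is surjective with kernel $\cO_X\xi_{m+1}$. The second factors through $\cO_X$. Since $H^{>0}(X,\cO)=0$, the map $\lambda$ is an isomorphism on $H^1$ and on $H^2$.

All the data lift locally from order $e$ to order $e+1$. The obstruction to lifting the scheme and the line bundles globally lies in $H^2(X,\mathcal T)$. Its image under $\lambda$ is the coboundary of the differences of local lifts of $\eta_e$, so the obstruction vanishes. The obstruction to lifting $\eta_e$ then lies in $H^1(X,\mathcal F)$. Changing the lift of the scheme and the bundles changes it by an arbitrary element of $\lambda H^1(X,\mathcal T)$. So it can be made zero.

Put $\wt R=\varprojlim H^0(X_e,\cO)$. Since $H^{>0}(X,\cO)=0$, this ring is $t$-torsion free and $\wt R/t=R$. Hence it is Noetherian, $F$-finite and strictly henselian. An ample line bundle lifts to all $X_e$. So the $X_e$ come from a projective $\wt R$-scheme $\wt X$, with $R\Gamma(\wt X,\cO)=\wt R$. It is regular, because the regular Cartier divisor $X$ contains all its closed points.

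The forms $\eta_e$ define a form modulo $dt$ on the torsor over $\wt X$. It lifts to a form $\wt\eta$ of weight $0$, since $H^1(\wt X,\cO)=0$. On the hypersurface $t=0$, the restriction of $d\wt\eta$ has kernel spanned by $\xi_{m+1}$. Moreover $\iota_{\xi_{m+1}}d\wt\eta=-dt$. Thus $d\wt\eta$ is nondegenerate along $t=0$, and hence everywhere.

(2) This follows from deformation theory, Grothendieck's existence theorem and Nakayama's lemma.

(3) The bundle $\Omega^1_{\wt X}|_X$ is an extension of $\Omega^1_X$ by $\cO_X$. The complex $R\Gamma(X,\cO)\otimes^L_R\kappa=\kappa$ lies in degree $0$, so it does not affect $H^1$.

(4) A chart on $\wt X$ restricts to a chart on $X$. In such charts one sees that $\bigoplus_{\chi\in\ZZ^m}\wt\cA_{(\chi,0)}/\mu_{m+1}$ is a quantization of $X$. We identify it with $\cA$. Then $\wt B/\mu_{m+1}=B$ and $\wt E_\h/\mu_{m+1}=E_\h$. Let $\wt\fp$ be the preimage of $\fp$, so that $\wt S/\mu_{m+1}=S$. A splitting bundle $\wt Q$ restricts to a twist of $Q$ by a line bundle. This line bundle extends, by Lemma~\ref{rigid}(2) and part (2). So we can arrange that $\wt Q$ restricts to $Q$, and then $(\wt\fp,\wt Q)$ defines the required operator.
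\end{proof}

\subsection{Versal Hamiltonian schemes}
Call a local Hamiltonian scheme \emph{versal} if $L_1,\dots,L_m$ span $\Pic X/p$. Given any local $X$, choose line bundles $L_{m+1},\dots,L_{m+s}$ which form a basis of $\Pic X/p$ modulo the span of $L_1,\dots,L_m$. Apply Proposition~\ref{twistor} to each in turn. The result $\wt X$ is versal, and $\Spec R\subset\Spec\wt R$ is cut out by the new moments. We call $\wt X$ a \emph{versal extension} of $X$.

The following statement replaces affineness of the generic twistor fiber.

\begin{lem}\label{drop}
If $y\in\Spec\wt R$ does not lie in $\Spec R$, then $\eps(\wt X_y)<\eps(X)$.
\end{lem}

\begin{proof}
Complete $L_{m+1},\dots,L_{m+s}$ to a basis of $\Pic\wt X/p$ using some of $L_1,\dots,L_m$. By Lemma~\ref{pic}, the Chern classes of this basis are part of a minimal set of generators of the module $C$ of $\wt X$. Relation \eqref{period} becomes a relation among these generators in which $c_1(\wt L_{m+i})$ has coefficient $t_{m+i}$. One of these coefficients is nonzero at $y$. Hence $\dim C\otimes\kappa(y)<\eps(\wt X)=\eps(X)$. Now use \eqref{semicont}.
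\end{proof}

\section{Vanishing of higher extensions}\label{s:vanish}

\subsection{The length inequality}
Let $X$ be a local Hamiltonian scheme, and let $E,F$ be pretilting bundles such that $\Ext^{>0}(E,F)$ has finite length over $R$. Its length over $R$ can grow under $\Phi$, because $\kappa$ need not be perfect. We therefore measure it as a bimodule. We must also allow for torsion in $\Pic X$, which we cannot yet exclude.

Suppose given a line bundle $N$ and isomorphisms $a:E\to E\otimes N$ and $b:F\otimes N\to F$. Taking determinants shows that $N$ is torsion. We call the operator
\[
u\longmapsto b\circ(u\otimes N)\circ a
\]
on $\Ext^{>0}(E,F)$ a \emph{symmetry}. A subgroup of $\Ext^{>0}(E,F)$ is \emph{stable} if it is preserved by $\End(E)$, by $\End(F)$ and by all symmetries. Let $\ell(E,F)$ be the maximal length of a chain of stable subgroups. This number is finite, and it is zero only if $\Ext^{>0}(E,F)=0$. It does not change if $E$ and $F$ are twisted by the same line bundle.

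\begin{prop}\label{length}
Assume that $X$ is versal, and let $\Phi$ be a Frobenius operator. Let $L$ be a line bundle which is not divisible by $p$ in $\Pic X$ modulo torsion. Then
\[
\sum_{i=0}^{p-1}\ell\big(\Phi(E\otimes L^i),\Phi(F\otimes L^i)\big)\le\ell(E,F).
\]
\end{prop}

The left hand side is defined by Lemma~\ref{phi}(3). The idea is that its $p$ terms are accounted for by the components of the single module $M(E,F)[\h^{-1}]$ at $p$ different primes.

\begin{proof}
\emph{Step 1: the primes.} Renumber the $L_j$ so that $L_1,\dots,L_d$ is a basis of $\Pic X/p$, and put $\Lambda=\ZZ^d\subset\ZZ^m$. We claim that $\Lambda/p$ acts freely on the primes of $B[\h^{-1}]$ over $\fm R^p((\h))$.

Let $\rho:\Pic X\to\Fp$ be a homomorphism. By \eqref{period} and Lemma~\ref{pic}, $\sum_j\rho(L_j)t_j\in\fm$. So the element $w=\h^{-1}\sum_j\rho(L_j)\mu_j$ satisfies $w^p-w\in\fm R^p((\h))$. Its value at each of our primes therefore lies in $\Fp$. But $\theta_\chi(w)=w+\rho(L_\chi)$. If $\theta_\chi$ fixes a prime, it follows that $\rho(L_\chi)=0$ for all $\rho$. For $\chi\in\Lambda$ this means $\chi\in p\Lambda$.

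\emph{Step 2: quantum symmetries.} Put $M=M(E,F)$ and $W=M[\h^{-1}]$. By \eqref{reduce}, $M/\h M$ has finite length. So $W$ has finite length over $B[\h^{-1}]$, and it is the direct sum of its localizations at maximal ideals.

Consider the invertible bimodules
\[
\cN=\cA_\chi\otimes_{\cO^p}N\fr,\qquad\chi\in\Lambda,\ N\in\Pic X .
\]
Their classes form an abelian group. The reduction of $\cN$ modulo $\h$ is $L_\chi\otimes N^p$, and every line bundle arises in this way. Isomorphisms $a:E_\h\to E_\h\otimes\cN$ and $b:F_\h\otimes\cN\to F_\h$ define an operator $u\mapsto b\circ(u\otimes\cN)\circ a$ on $M$ and on $W$. We call it a \emph{quantum symmetry}.

Quantum symmetries form a group, which normalizes the actions of $\End(E_\h)$ and $\End(F_\h)$. They are $R^p[[\h]]$-linear, and they permute the localizations of $W$ by translating the primes by $\chi$. For every $\chi$ which occurs, $L_\chi$ is divisible by $p$ modulo torsion, since $L_\chi\otimes N^p$ is torsion. Call a $B[\h^{-1}]$-submodule of $W$ \emph{stable} if it is preserved by the two endomorphism algebras and by all quantum symmetries.

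\emph{Step 3: chains of stable submodules of $W$ have length at most $\ell(E,F)$.} Let $M_0\subsetneq M_1\subsetneq\cdots$ be the preimages in $M$ of such a chain. The quotients $M/M_j$ have no $\h$-torsion. So the groups $M_j/\h M_j$ form a strictly increasing chain in $M/\h M\subset\Ext^{>0}(E,F)$. Endomorphisms of $E$ and $F$ lift to the deformations. So do the isomorphisms $a,b$ in the definition of a symmetry, because $\Ext^1(E,E)=\Ext^1(F,F)=0$. Thus every symmetry is the reduction of a quantum symmetry, and the subgroups $M_j/\h M_j$ are stable.

\emph{Step 4: the component at $\fp$.} By \eqref{generic},
\[
W_\fp\otimes_BS=\Ext^{>0}\big((\Phi E)_S,(\Phi F)_S\big).
\]
The right hand side is a faithfully flat base change of $\Ext^{>0}(\Phi E,\Phi F)$. Let $H\subset\Ext^{>0}(\Phi E,\Phi F)$ be a stable subgroup, and let $H_S$ be its base change. We claim that $H_S$ comes from a submodule of $W_\fp$, which is preserved by the endomorphism algebras and by the quantum symmetries fixing $\fp$.

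First, $H_S$ is preserved by the endomorphisms of $(\Phi E)_S$ and $(\Phi F)_S$. It is also preserved by every symmetry defined by isomorphisms $a,b$ over $S$. Indeed, by Lemma~\ref{rigid}(2), such $a$ and $b$ differ by automorphisms from isomorphisms defined on $X$.

Next, let $\gamma$ be an automorphism of $S$ over $B$. Then $\gamma^*Q$ is another splitting bundle, so $\gamma^*Q\cong Q\otimes N_S$ for some $N\in\Pic X$. The isomorphism $(\Phi E)_S\cong E_\h\otimes Q$ now gives two descriptions of $\gamma^*(\Phi E)_S$: as $(\Phi E)_S$ and as $(\Phi E\otimes N)_S$. The same holds for $F$, with the same $N$. Hence the action of $\gamma$ on $W_\fp\otimes_BS$ differs by a symmetry over $S$ from its action on the base change of $\Ext^{>0}(\Phi E,\Phi F)$. So it preserves $H_S$. Modulo any power of $\fp$, the ring $S$ is a union of finite \'etale Galois extensions of the corresponding quotient of $B[\h^{-1}]$. By Galois descent, $H_S$ comes from a unique submodule of $W_\fp$.

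Finally, a quantum symmetry fixing $\fp$ has $\chi\in p\Lambda$, by Step 1. Its bimodule is then $\cA_0\otimes N\fr$ for some $N$. So it is $B$-linear, and over $S$ it becomes a symmetry for the line bundle $N_S$. It therefore preserves $H_S$, and the claim follows.

Let $H^\sharp\subset W$ be the sum of the translates of this submodule of $W_\fp$ under all quantum symmetries. Then $H^\sharp$ is stable, and its component at $\fp$ is the submodule we started with. We obtain a chain of $\ell(\Phi E,\Phi F)$ strict inclusions between stable submodules of $W$. They are all supported on the orbit of $\fp$ under quantum symmetries.

\emph{Step 5: summing over $i$.} Choose a bimodule $\cN$ as in Step 2 with reduction $L$, and let $\chi$ be its label. Then $(E\otimes L^i)_\h=E_\h\otimes\cN^{i}$, and similarly for $F$. Tensoring with $\cN^i$ identifies $M(E,F)$ with $M(E\otimes L^i,F\otimes L^i)$. This respects endomorphisms and quantum symmetries, and translates the primes by $i\chi$.

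Apply Step 4 to the twisted pair. We get a chain of stable submodules of $W$ whose length is the $i$-th term of the sum. It is supported on the orbit of a translate $\fp_i$ of $\fp$. Suppose that $\fp_i$ and $\fp_j$ lie in one orbit. By Steps 1 and 2, $L^{i-j}$ is then divisible by $p$ modulo torsion, so $i=j$. Thus the $p$ chains have disjoint supports and can be concatenated. Step 3 finishes the proof.
\end{proof}

\subsection{The vanishing theorem}
A \emph{word} is a composition of copies of a fixed Frobenius operator $\Phi$ and of twists by line bundles. An \emph{$L$-word} is a word in which all twists are by powers of $L$. By Lemma~\ref{phi}(1), an $L$-word has the form $E\mapsto\Phi^r(E\otimes L^\lambda)$. By Lemma~\ref{phi}(3), applying a word to both $E$ and $F$ never enlarges the support of $\Ext^{>0}(E,F)$.

\begin{thm}\label{vanishing}
Let $X$ be a local Hamiltonian scheme with a Frobenius operator $\Phi$ and an ample line bundle $L$. For any pretilting bundles $E,F$ there is an $L$-word $\Psi$ with $\Ext^{>0}(\Psi E,\Psi F)=0$.
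\end{thm}

\begin{proof}
We use induction on the pair $(\eps(X),\dim R)$, ordered lexicographically. If the closed fiber of $X$ is finite, then $X$ is affine and there is nothing to prove. So assume that the closed fiber contains a curve.

Let $\wt X$ be a versal extension. Extend $L,E,F$ and $\Phi$ to it by Proposition~\ref{twistor}, keeping the same letters. By Nakayama's lemma, at a point of $\Spec R$ the group $\Ext^{>0}$ vanishes for bundles on $\wt X$ if and only if it vanishes for their restrictions to $X$. So it suffices to find $\Psi$ on $\wt X$.

Suppose that the support of $\Ext^{>0}_{\wt X}(E,F)$ contains a nonclosed point $y$. There are two cases.
\begin{itemize}
\item If $y\in\Spec R$, the induction hypothesis applies to $X_y$. Indeed, $\eps(X_y)\le\eps(X)$ by \eqref{semicont}, and the base has smaller dimension.
\item If $y\notin\Spec R$, it applies to $\wt X_y$, by Lemma~\ref{drop}.
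\end{itemize}
In both cases Lemma~\ref{phi}(2) gives an $L$-word which removes $y$ from the support. The support thus shrinks strictly. Since $\Spec\wt R$ is Noetherian, after finitely many steps we may assume that $\Ext^{>0}_{\wt X}(E,F)$ has finite length.

The bundle $L$ has positive degree on a curve, so it is not infinitely $p$-divisible modulo torsion. Hence $L^e\cong N^a$ for some $e,a\ge1$ and some line bundle $N$ which is not divisible by $p$ modulo torsion. Put
\[
\ell_r(\lambda)=\ell\big(\Phi^r(E\otimes N^\lambda),\Phi^r(F\otimes N^\lambda)\big).
\]
By Lemma~\ref{phi}(1), this depends only on $\lambda$ modulo $p^r$, and
\[
\Phi^{r+1}(E\otimes N^{\lambda+ip^r})\cong\Phi\big(\Phi^r(E\otimes N^\lambda)\otimes N^i\big).
\]
So Proposition~\ref{length} gives $\sum_{i=0}^{p-1}\ell_{r+1}(\lambda+ip^r)\le\ell_r(\lambda)$. Therefore, for all $r$,
\[
\sum_{\lambda\in\ZZ/p^r}\ell_r(\lambda)\le\ell(E,F).
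\]
The number of multiples of $a$ in $\ZZ/p^r$ tends to infinity with $r$. Hence $\ell_r(\lambda)=0$ for some $r$ and some multiple $\lambda$ of $a$. Then $N^\lambda$ is a power of $L$, and we have found the required word.
\end{proof}

\section{Tilting bundles}\label{s:tilt}

\subsection{Generation}
Let $X$ be a local Hamiltonian scheme with a Frobenius operator $\Phi$ and an ample line bundle $L$. Say that a bundle $E$ is \emph{resolved by} $(F_1,\dots,F_d)$ if there are exact sequences of vector bundles
\[
0\to K_j\to F_j^{\oplus a_j}\to K_{j-1}\to0\qquad(1\le j\le d),
\]
with $K_0=E$ and $\Ext^{>0}(F_j,K_{j-1})=0$. Fix $d>\dim X$. Then $\Ext^d(E,K_d)=0$, so $E$ is a direct summand of the complex $F_d^{\oplus a_d}\to\dots\to F_1^{\oplus a_1}$ in the derived category. In particular $E$ lies in the thick subcategory generated by the $F_j$.

\begin{lem}\label{resolved}
If $E$ is resolved by $(F_1,\dots,F_d)$ and all these bundles are pretilting, then $\Phi E$ is resolved by $(\Phi F_1,\dots,\Phi F_d)$.
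\end{lem}

\begin{proof}
Suppose that $K_{j-1}$ has been deformed to a locally free $\cA_0$-module $K_{j-1,\h}$, starting with $K_{0,\h}=E_\h$. As in \eqref{reduce}, there are no higher extensions from $F_{j,\h}$ to $K_{j-1,\h}$. So the given surjection lifts to a surjection $F_{j,\h}^{\oplus a_j}\to K_{j-1,\h}$. Its kernel is a deformation of $K_j$. Tensoring all these sequences with $Q$ shows that $(\Phi E)_S$ is resolved by the $(\Phi F_j)_S$. Now apply Lemma~\ref{rigid}(1).
\end{proof}

By Serre's theorems, $\cO_X$ is resolved by $(L^{-k_1},\dots,L^{-k_d})$ for some integers $k_j\ge1$. Fix $D\ge\max k_j$.

\begin{prop}\label{generate}
For every word $\Psi$, the bundle $\bigoplus_{i=0}^{D-1}\Psi(L^{-i})$ generates $\Perf(X)$.
\end{prop}

\begin{proof}
By Lemma~\ref{resolved}, $\Psi(L^\nu)$ is resolved by the bundles $\Psi(L^{\nu-k_j})$, for each $\nu\in\ZZ$. By induction on $\nu$, the thick subcategory in question contains $\Psi(L^\nu)$ for all $\nu\ge0$. If $\Phi$ occurs $r$ times in $\Psi$, then $\Psi(L^{jp^r})\cong\Psi(\cO)\otimes L^j$. The bundles $L^j$ with $j\ge0$ generate $D_{\rm qc}(X)$. So do their tensor products with any nonzero vector bundle. Compact generators of $D_{\rm qc}(X)$ generate $\Perf(X)$ as a thick subcategory.
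\end{proof}

\begin{thm}\label{localtilt}
Every local Hamiltonian scheme $X$ has a tilting bundle, and $\Pic X$ is torsion free.
\end{thm}

\begin{proof}
Line bundles on $X$ are pretilting. Apply Theorem~\ref{vanishing} in turn to the finitely many pairs obtained from $(L^{-i},L^{-j})$, $0\le i,j<D$. Each new word preserves the vanishing already achieved. We obtain a word $\Psi$ such that $T=\bigoplus_{i=0}^{D-1}\Psi(L^{-i})$ is pretilting. It is tilting by Proposition~\ref{generate}.

The algebra $\End(T)$ is finite over a henselian local ring. So $K_0(X)=K_0(\End T)$ is the free abelian group on the distinct indecomposable summands of $T$. Suppose that $N^e\cong\cO$ with $e\ge1$. Then $x=[N]-1$ is nilpotent and $(1+x)^e=1$, so $x$ is torsion. Thus $x=0$, and taking determinants gives $N\cong\cO$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Assume (1). By Theorem~\ref{localtilt}, each $X_y$ has a tilting bundle. It extends over an affine \'etale neighbourhood $V$ of $y$. After shrinking $V$ it is pretilting. Generation means that finitely many powers of an ample bundle are obtained from it by finitely many shifts, cones and summands. This also holds after shrinking $V$. So (2) holds.

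Assume (2), and let $T$ be a tilting bundle on $X_y$. The class of $\cO$ in $K_0(X_y)$ is an integral combination of classes of summands of $T$. So some summand $T_1$ has rank prime to $p$. The trace then splits $\cO$ off $\cEnd(T_1)$, and $H^{>0}(X_y,\cO)=0$. This proves (1).

Finally, suppose that $\pi$ is conical, with $Y=\Spec A$ and vertex $y_0$. The argument here is that of \cite[Theorem 1.8]{Kal} and of Vologodsky's appendix to \cite{BF}. We recall it to show that the characteristic plays no role. Let $T$ be a tilting bundle on the base change of $X$ to the completion $\widehat A$ at $y_0$.

First, $g^*T\cong T$ for all $g\in k^\times$. To see this, pull $T$ back by the action and by the projection to the base change of $X$ to $\varprojlim_e k[g^{\pm1}]\otimes A/A_{>e}$. The two bundles agree at $g=1$. Since $\Ext^1(T,T)=0$, the identity extends to a homomorphism between them, as in Lemma~\ref{rigid}(2). It is an isomorphism for $g$ in a nonempty open subset of $\Gm$, and such a subset generates the group.

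Let $T_e$ be the restriction of $T$ to the projective $k$-scheme $X\otimes_AA/A_{>e}$. The pairs $(g,\ g^*T_e\xrightarrow{\sim}T_e)$ form a linear algebraic group $G_e$ which surjects onto $\Gm$. The maps $G_{e+1}\to G_e$ have unipotent kernels. After we replace each $G_e$ by the stable image of the later ones, these maps are surjective. So we can choose maximal tori which map isomorphically to each other. Choose a cocharacter of this torus with nontrivial image in $\Gm$. It makes all $T_e$ compatibly equivariant for a positive power of the given action.

Passing to $\Gm$-finite sections, we see that $T$ is the base change of an equivariant coherent sheaf on $X$. The set of points of $Y$ over which this sheaf is a tilting bundle is open and invariant, and it contains $y_0$. So it is all of $Y$. \qed

\section{Global derived equivalences}\label{s:global}

\subsection{Setup}
Let $X$ and $X^+$ be as in Theorem~\ref{B}. The variety $Y$ is normal, so generators of the two canonical bundles agree up to a unit on $Y$. A divisor on one variety which is exceptional over the other would be a zero of this generator. Hence $X$ and $X^+$ are isomorphic in codimension $1$. We identify their Picard groups. The form $\eta$ extends to $X^+$, and $d\eta$ remains nondegenerate. By \cite[Theorem 1]{CR}, smooth varieties over a perfect field which are properly birational over $Y$ have the same higher direct images of $\cO$. So $R\pi^+_*\cO_{X^+}=\cO_Y$.

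A proper birational map between regular surfaces which is an isomorphism in codimension $1$ is an isomorphism. So $X$ and $X^+$ agree over an open set $Y^\circ\subset Y$ whose complement has codimension at least $3$. Let $U$ be the common preimage of $Y^\circ$. We use the same notation after \'etale base change or strict localization on $Y$.

\begin{lem}\label{CM}
Let $E$ be a pretilting bundle over an affine \'etale $Y$-scheme, or over a strict localization of $Y$. Then $\End(E)$ is a maximal Cohen--Macaulay module, and $H^1(U,\cEnd E)=0$. Moreover $\End(E)=\End\big((\pi_*E)^{\vee\vee}\big)$.
\end{lem}

\begin{proof}
The canonical bundle is trivial and $\cEnd E$ is self-dual. By Grothendieck duality, $R\Gamma(\cEnd E)=\End(E)$ is isomorphic to its own dual, up to the shift by the dimension. So it is maximal Cohen--Macaulay. Its depth along the complement of $Y^\circ$ is then at least $3$, which gives the vanishing. In the last formula both sides are reflexive, and they agree in codimension $1$.
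\end{proof}

\subsection{The normalized Frobenius operator}
Fix $y\in Y$. Since $m=0$, there is only one choice of $\fp$, and a Frobenius operator on $X_y$ depends only on the splitting bundle $Q$. Let $\sigma$ be as in Proposition~\ref{split}. Then $\sigma^*Q$ and $Q^\vee$ split the same algebra. So $\sigma^*Q\cong Q^\vee\otimes N$ as modules, for a line bundle $N$.

By Lemma~\ref{rigid}(2), $\sigma$ acts trivially on the Picard group. Hence $(\det Q)^2\cong N^{p^n}$, and $N$ is a square. After twisting $Q$ we may assume that
\begin{equation}\label{selfdual}
\sigma^*Q\cong Q^\vee .
\end{equation}
The Picard group is torsion free by Theorem~\ref{localtilt}. So $\det Q$ is now trivial, and this property determines $Q$ up to isomorphism.

From now on $\Phi$ denotes the resulting operator on each $X_y$, and $\Phi^+$ denotes the one on $X_y^+$. We show that it varies well with $y$, and that it is compatible with the birational map.

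\begin{lem}\label{open}
Let $E$ be a pretilting bundle over an affine \'etale neighbourhood $V$ of $y$. After passing to a smaller \'etale neighbourhood, there is a bundle $F$ on $X\times_YV$ with $F_{y'}\cong\Phi(E_{y'})$ for all $y'\in V$.
\end{lem}

\begin{proof}
Shrink $V=\Spec R$ so that $\Phi(E_y)$ extends to a bundle $F$. The quantization and $E_\h$ exist over $R^p[[\h]]$. Let $S_{y'}$ be the ring $S$ attached to a point $y'$. The map $R^p((\h))\to S_y$ is regular, being obtained from strict localizations and a completion of excellent rings.

Over $S_y$ we have a splitting bundle $Q$, a trivialization of $\det Q$, and an isomorphism between $E_\h\otimes Q$ and the pull-back of $F\fr$. By Popescu's theorem these data exist over a smooth $R^p((\h))$-scheme $V_1$ whose image contains the prime $yR^p((\h))$. This image contains the locus where some Laurent series is invertible, and one coefficient of the series is nonzero at $y$. At any $y'$ where that coefficient is nonzero, the map $\Spec S_{y'}\to\Spec R^p((\h))$ lifts to $V_1$. For such $y'$ we get $F_{y'}\cong\Phi(E_{y'})$.
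\end{proof}

\begin{lem}\label{samequant}
The quantizations $\cA$ of $X_y$ and $\cA^+$ of $X_y^+$ are isomorphic on $U$.
\end{lem}

We do not know that $H^1(U,B^1)=0$, so the proof of Proposition~\ref{quantization} does not apply. Instead we compare both quantizations with differential operators. This comparison is due to Bogdanova and Vologodsky \cite{BV}; see also \cite{BKTV}. We need only its local form.

\begin{proof}
Let $\cK=\cO^p((\h))$, a sheaf on the affine \'etale site. Let $\cD$ be the quotient of $\cD_X\otimes_{\cO^p}\cK$ by the relations $v^p-v^{[p]}=(\eta(v)/\h)^p$, for vector fields $v$. Thus $\cD$ is $\cD_{X,\alpha}$ for $\alpha=\eta\fr/\h^p$. The same definition applies to $X^+$, and the two sheaves agree on $U$.

In a chart, the elements $x_i$ and $\h\partial_{x_i}-\partial_{x_i}(f)$ of $\cD$ satisfy the relations of the Weyl algebra. The elements $y_i$ and $\h\partial_{y_i}-\partial_{y_i}(f)$ commute with them. These generate a matrix algebra, since $(\h\partial_{y_i}-\partial_{y_i}(f))^p=0$. So $\cA[\h^{-1}]\otimes_\cK\cD^{\rm op}$ is locally a matrix algebra over $\cK$. For a regular ring $C$ we have $\Pic C((\h))=\Pic C$, so automorphisms of such matrix algebras are locally inner. We obtain a class $\delta\in H^2(X_y,\cK^\times)$, and likewise a class $\delta^+$ on $X_y^+$.

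Put $\cG_s=(1+\h\cO^p[[\h]])/(1+\h^s\cO^p[[\h]])$. Division by the leading term is a homomorphism $\cK^\times\to\cG_s$. The sheaf $\cG_s$ is an iterated extension of copies of $\cO^p$. So $\delta$ and $\delta^+$ have zero image in $H^2(\cG_s)$. Hence the class of $\cA[\h^{-1}]\otimes\cA^+[\h^{-1}]^{\rm op}$ has zero image in $H^2(U,\cG_s)$.

Choose isomorphisms $\varphi_i:\cA\to\cA^+$ on a finite covering of $U$ by charts. Suppose that they agree modulo $\h^s$, with $s\ge2$ even. By Lemma~\ref{aut}, applied repeatedly, $\varphi_i^{-1}\varphi_j$ is conjugation by an element $v_{ij}\equiv1+\h^{s-1}g_{ij}$ modulo $\h^s$. The class just considered is represented, up to sign, by $v_{ij}v_{jk}v_{ik}^{-1}$. Its image in $H^2(U,\cG_s)$ is therefore the image of $[dg_{ij}]$ under
\[
H^1(U,B^1)\longrightarrow H^2(U,\cO^p)\xrightarrow{\ c\,\mapsto\,1+\h^{s-1}c\ }H^2(U,\cG_s).
\]
Both maps are injective, because $H^1(U,\cO)=0$ by Lemma~\ref{CM}. So $[dg_{ij}]=0$. We can thus modify the $\varphi_i$, without changing them modulo $\h^s$, so that they agree modulo $\h^{s+2}$. In the limit they glue.
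\end{proof}

\begin{prop}\label{compare}
Let $E$ and $E^+$ be pretilting bundles on $X_y$ and $X_y^+$ which are isomorphic on $U$. Then $\Phi E$ and $\Phi^+E^+$ are isomorphic on $U$.
\end{prop}

\begin{proof}
Identify the two quantizations on $U$. Since $H^1(U,\cEnd E)=0$, the formal deformations $E_\h$ and $E_\h^+$ are isomorphic on $U$.

These formal isomorphisms are algebraic, because a vector bundle on $U_{R^p[[\h]]}$ has the same sections as its $\h$-adic completion. Here $R$ is the strict henselization of $Y$ at $y$. For the pull-back of a line bundle $N$ on $X_y$, this holds since $H^0(U,N)$ is a finite $R$-module. Any vector bundle is the kernel of a map between sums of such line bundles, as one sees by dualizing a presentation of its dual.

So $Q$ and $Q^+$ split the same algebra on $U_S$, and they differ there by a line bundle $N$. The group $\Pic U_S$ is a quotient of $\Pic X_y$, so $\sigma$ acts trivially on it. Then \eqref{selfdual} gives $N^2\cong\cO$. The determinants give $N^{p^n}\cong\cO$. Hence $N$ is trivial, and $(\Phi E)_S\cong(\Phi^+E^+)_S$ on $U_S$. Now apply Lemma~\ref{rigid}(1).
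\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Let $L$ be relatively ample on $X$, and let $L_+$ be relatively ample on $X^+$. Since $Y$ is quasi-compact, there is one integer $D$ for which Proposition~\ref{generate} applies to $(X_y,L)$ and to $(X_y^+,L_+)$ for all $y$.

Let $\Psi$ be a word in $\Phi$ and in twists by global line bundles. Let $\Psi^+$ be the same word with $\Phi^+$ in place of $\Phi$. For $y\in Y$ put
\[
T_y=\bigoplus_{i=0}^{D-1}\big(\Psi(L^{-i})\oplus\Psi(L_+^{-i})\big)\quad\text{on }X_y,
\]
and define $T_y^+$ on $X_y^+$ in the same way. These bundles generate, by Proposition~\ref{generate}. They agree on $U$, by Proposition~\ref{compare}. By Lemma~\ref{open}, applied to each summand and each letter of $\Psi$, both families come from vector bundles \'etale locally on $Y$.

So the set of $y$ for which $T_y$ or $T_y^+$ is not pretilting is closed. Following $\Psi$ by a further word does not enlarge this set. By Theorem~\ref{vanishing}, a suitable $L$-word followed by a suitable $L_+$-word removes any given point from it. Since $Y$ is Noetherian, we can choose $\Psi$ so that the set is empty. Then all $T_y$ and $T_y^+$ are tilting.

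Call an affine \'etale $V\to Y$ \emph{small} if there are tilting bundles $T_V$ on $X\times_YV$ and $T_V^+$ on $X^+\times_YV$ which agree on $U$ and have the localizations $T_y$ and $T_y^+$ at all points. Small schemes cover $Y$, and an affine scheme \'etale over a small one is small.

Let $\add T_V$ be the category of direct summands of finite sums of copies of $T_V$. A bundle $E$ lies in it if and only if the composition map $\Hom(T_V,E)\otimes\Hom(E,T_V)\to\End(E)$ is surjective. This can be checked on strict localizations. So $\add T_V$ does not depend on the choice of $T_V$, and the same holds for $\add T_V^+$.

By Lemma~\ref{CM}, the functor $E\mapsto(\pi_*E)^{\vee\vee}$ and its analogue for $\pi^+$ identify $\add T_V$ and $\add T_V^+$ with one and the same full subcategory of $\Coh V$. These functors commute with \'etale pull-back. We obtain equivalences of dg categories
\[
\Perf(X\times_YV)\xleftarrow{\ \sim\ }C^b(\add T_V)\simeq C^b(\add T_V^+)\xrightarrow{\ \sim\ }\Perf(X^+\times_YV),
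\]
where $C^b$ denotes bounded complexes. They are $\cO(V)$-linear and natural in the small scheme $V$. Take the homotopy limit over all small $V$. By \'etale descent for perfect complexes, this gives a $Y$-linear equivalence $\Perf(X)\simeq\Perf(X^+)$. Both varieties are smooth, so the theorem follows. \qed

\section{Applications and examples}\label{s:appl}

\subsection{Descent of the classes $[\cD_{X,\alpha}]$}
\begin{proof}[Proof of Corollary~\ref{C}]
Identify $X\fr\to Y\fr$ with $X\to Y$ as a morphism of abstract schemes. Put $\nu_X=\cO_X^\times/\cO_X^{\times p}$, and define $\nu_Y$ similarly. By \cite[Sect.~1]{KT}, the class $[\cD_{X,\alpha}]$ is the image of $\alpha$ under the connecting maps
\[
H^0(X,\Omega^1)\to H^1(X,\nu_X)\to H^2(X,\Gm).
\]
By Lemma~\ref{AS}, its image in the middle group vanishes \'etale locally on $Y$. So it comes from $H^1(Y,\pi_*\nu_X)$. The cokernel of $\nu_Y\hookrightarrow\pi_*\nu_X$ has stalks $\Pic(X_y)[p]$, which vanish by Theorem~\ref{localtilt}. Thus the class comes from $H^1(Y,\nu_Y)$. Its image in $H^2(Y,\Gm)$ is killed by $p$ and pulls back to $[\cD_{X,\alpha}]$.
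\end{proof}

\subsection{Conical symplectic resolutions}
Recall that a \emph{noncommutative crepant resolution} of a normal Gorenstein domain $A$ is an algebra $\End_A(M)$, with $M$ nonzero reflexive, which is maximal Cohen--Macaulay over $A$ and has finite global dimension.

\begin{cor}
Let $\pi:X\to Y=\Spec A$ be a projective conical resolution of a normal variety over $k$. Assume that $X$ has a symplectic form $\omega$ of weight $w$ prime to $p$, and that $H^i(X,\cO_X)=0$ for $i>0$. Then $A$ has a noncommutative crepant resolution which is derived equivalent to every projective crepant resolution of $Y$.
\end{cor}

\begin{proof}
If $\xi$ is the Euler vector field, Cartan's formula gives $\omega=d(w^{-1}\iota_\xi\omega)$. So Theorem~\ref{A} provides a tilting bundle $T$ on $X$. The duality argument of Lemma~\ref{CM}, applied to $\cO_X$, shows that $A$ is Gorenstein. The same lemma shows that $\End(T)$ is a noncommutative crepant resolution. It is derived equivalent to $X$, and hence to every other projective crepant resolution by Theorem~\ref{B}.
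\end{proof}

For the usual weights $w=1$ and $w=2$, the condition on $w$ holds for every odd $p$. As an example, let $G$ be a simply connected semisimple group with Borel subgroup $B$, and let $p$ be an odd good prime for $G$. Then $H^i(T^*(G/B),\cO)=0$ for $i>0$, by \cite{KLT}. So Theorem~\ref{A} gives a tilting bundle on $T^*(G/B)$. This includes the primes below the Coxeter number, where the construction of \cite{BMR} has no regular parameter.

\end{document}
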